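\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\JJ}{\mathcal J}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}

\title{Symplectic lattices and multiplicities of divisors on abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine asymptotically the largest multiplicity of a divisor on a general polarized abelian variety $(A,L)$ of large dimension $g$. It agrees with the value $(L^g)^{1/g}$ predicted by a parameter count, up to a factor $1+O(\log g/g)$ that does not depend on the type of $L$. In particular, on a general principally polarized abelian variety every divisor in $|m\Theta|$ has multiplicity at most $m(g/e+O(\log g))$ at every point. This improves the bound $mg$ of Ein and Lazarsfeld, and the constant $1/e$ is optimal.
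\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(A,L)$ be a polarized abelian variety of dimension $g$. The singularities of divisors in the multiples of $L$ are measured by the infinitesimal width
$$\mu(A,L)=\sup\{\mult_x D \mid D \text{ is an effective $\QQ$-divisor},\ D\equiv L\},$$
where $\equiv$ denotes numerical equivalence. By translation, it does not depend on $x\in A$. We have $h^0(mL)=m^gL^g/g!$, and a point of multiplicity $k$ imposes at most $\binom{k+g-1}{g}$ conditions. Hence
\begin{equation}\label{count}
\mu(A,L)\geq (L^g)^{1/g}.
\end{equation}
How close \eqref{count} is to an equality for a general $(A,L)$ is the analogue of Nagata's problem for one point on an abelian variety.

For a principal polarization $\Theta$, the right side of \eqref{count} is $(g!)^{1/g}\sim g/e$. In the other direction, Koll\'ar \cite{K} proved that $\mult_x\Theta\leq g$, and Ein and Lazarsfeld \cite{EL} extended this to $\mu(A,\Theta)\leq g$. Hacon \cite{H}, Debarre and Hacon \cite{DH} and Lozovanu \cite{Lo} obtained refinements for indecomposable or simple abelian varieties. As far as we know, the leading term $g$ in the bound for $\mu$ has not been lowered, even for a very general $(A,\Theta)$. Bounds of size $g/e$ are known for isolated singular points of $\Theta$ itself, by Codogni, Grushevsky and Sernesi \cite{CGS} and by Musta\c{t}\u{a} and Popa \cite{MP}.

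A related invariant is the Seshadri constant $\varepsilon$, which concerns curves rather than divisors. Lazarsfeld \cite{L1} and Bauer \cite{B} showed that $\varepsilon\geq \frac14(2L^g)^{1/g}$ for a very general $(A,L)$, using the lattices with long periods found by Buser and Sarnak \cite{BS}. One has $\mu\leq L^g/\varepsilon^{g-1}$, but this inequality gives the leading term of $\mu$ only if $\varepsilon^g/L^g$ tends to $1$.

In this paper we prove that a general $(A,L)$ of any polarization type satisfies
$$L^g\leq \mu(A,L)^g<740\,g^4\,L^g.$$
This is Theorem~\ref{main}. Its first ingredient is Theorem~\ref{criterion}, which bounds $\mu$ whenever a Euclidean ball covers $A$ evenly in the mean square. In Theorem~\ref{lattice}, we find period lattices for which this happens once the ball is polynomially larger in volume than $A$. We deduce the optimal constant $1/e$ for pluri-theta divisors in Corollary~\ref{theta}, and a bound for any number of points in Corollary~\ref{points}.

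The plan of choosing a period lattice by averaging and then applying semicontinuity is that of \cite{BS, L1, B}. Those papers use a ball that embeds in $A$, whereas our ball wraps around $A$ many times. Second moments of lattice coverings go back to Rogers and Schmidt, cf.\ \cite{R}, and evenly distributed coverings are studied in \cite{ORW}. Bounding multiplicities by Jensen's formula is classical, cf.\ \cite{BoL}. All varieties are defined over $\CC$, and $g\geq2$.

Write $A=\CC^g/\Lambda$, with coordinates in which the Hermitian form of $L$ is the standard one. Then $\Lambda$ has covolume $\chi=L^g/g!$. Integrals over $A$ are taken with respect to the Haar probability measure, and $\|\cdot\|$ is the norm of $L^2(A)$. For $t>0$, the ball
$$B_t=\{z\in\CC^g \mid \pi|z|^2\leq t\}$$
has volume $t^g/g!$. The uniform probability measure on $B_t$ pushes forward to a measure on $A$ with density
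$$\rho_t(x)=\frac{\chi}{\vol B_t}\,\#\{z\in B_t\mid z\bmod\Lambda=x\}.$$
Define the discrepancy
$$\eta(t)=\|\rho_t-1\|.$$

Let $D\equiv L$ be an effective $\QQ$-divisor and choose $m\geq 1$ such that $mD$ is integral. By the Appell--Humbert theorem, the pullback of $mD$ to $\CC^g$ is the divisor of an entire function $\theta$ for which $|\theta(z)|^2e^{-\pi m|z|^2}$ is $\Lambda$-periodic, cf.\ \cite[Chapters 2 and 3]{BL}. Scale $\theta$ so that this periodic function has maximum $1$. We call
\begin{equation}\label{potential}
w(z)=\pi|z|^2-\frac1m\log|\theta(z)|^2
\end{equation}
the potential of $D$. It is a function $A\to[0,\infty]$ that vanishes at some point. We need a bound for $\|w\|$ that is independent of $D$ and does not deteriorate with $g$. It will follow from an estimate in one variable.

\begin{lemma}\label{disc}
Let $h\geq0$ be superharmonic on the disc $|\zeta|^2<e$, with $h(0)<\infty$. Then the Fourier coefficients of $h$ on the unit circle satisfy
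$$\hat h(0)\leq h(0)\quad\text{and}\quad |\hat h(n)|\leq \frac{h(0)}{|n|}\ \text{ for } n\neq0.$$
\end{lemma}

\begin{proof}
The first claim is the mean value inequality. For the second, we may assume $n\geq1$, since $h$ is real. Rescale so that $h$ is defined on the unit disc and the circle has radius $r=e^{-1/2}$. By the Riesz--Herglotz representation, $h$ is an integral of Poisson kernels and Green functions against positive measures. So it suffices to treat these two kinds of functions.

A Poisson kernel has $h(0)=1$ and $|\hat h(n)|=e^{-n/2}\leq 1/n$.

Let $h(\zeta)=\log|1-\bar a\zeta|-\log|\zeta-a|$ with $|a|=e^{-s}$, so that $h(0)=s>0$. Expanding the logarithms gives
$$2n\,\hat h(n)=
\begin{cases}
(r/a)^n-(\bar ar)^n & \text{if } s\leq 1/2,\\
(\bar a/r)^n-(\bar ar)^n & \text{if } s\geq 1/2.
\end{cases}$$
In the first case, the convexity of $\sinh$ on $[0,\infty)$ yields
$$n|\hat h(n)|=e^{-n/2}\sinh(ns)\leq 2s\,e^{-n/2}\sinh(n/2)\leq s.$$
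In the second case, $n|\hat h(n)|=e^{-ns}\sinh(n/2)\leq 1/2\leq s$.
\end{proof}

\begin{lemma}\label{norm}
Suppose $\eta(t)\leq 1/4$. Then the potential $w$ of every effective $\QQ$-divisor $D\equiv L$ satisfies $\|w\|\leq 12t$.
\end{lemma}

\begin{proof}
Choose $z_0$ with $w(z_0)=0$. For $\xi\in\CC^g$, put $q=\pi|\xi|^2$ and
$$h(\zeta)=w(z_0+\zeta\xi)+q(e-|\zeta|^2).$$
The function $\pi|z_0+\zeta\xi|^2-q|\zeta|^2$ is harmonic in $\zeta$, so $h$ is superharmonic by \eqref{potential}. It is nonnegative for $|\zeta|^2<e$, and $h(0)=eq$. On the unit circle we have $w(z_0+\zeta\xi)=h(\zeta)-(e-1)q$. By Lemma~\ref{disc}, the mean of this function lies in $[0,q]$, and its $n$-th Fourier coefficient has modulus at most $eq/|n|$ for $n\neq 0$. Parseval's identity gives
\begin{equation}\label{circle}
\frac1{2\pi}\int_0^{2\pi}w(z_0+e^{i\alpha}\xi)^2\,d\alpha\leq\Big(1+\frac{e^2\pi^2}{3}\Big)q^2\leq 26q^2.
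\end{equation}

Now take $\xi=\xi_1+\xi_2$, where $\xi_1,\xi_2$ are independent and uniformly distributed in $B_t$. Write $\EE$ for the expectation, $q_j=\pi|\xi_j|^2$, and $\langle\ ,\ \rangle$ for the real inner product on $\CC^g=\RR^{2g}$. Then $q=q_1+q_2+2\pi\langle\xi_1,\xi_2\rangle$. Given the lengths of $\xi_1$ and $\xi_2$, the last term has mean $0$ and mean square $2q_1q_2/g$. Hence
$$\EE\, q^2\leq 4t^2+\frac{2t^2}{g}\leq 5t^2.$$
The distribution of $\xi$ is invariant under multiplication by $e^{i\alpha}$. So \eqref{circle} implies
$$\EE\, w(z_0+\xi)^2\leq 130t^2.$$

On the other hand, the image of $\xi$ in $A$ has density
$$\rho_t*\rho_t=1+(\rho_t-1)*(\rho_t-1).$$
By the Cauchy--Schwarz inequality, this is at least $1-\eta(t)^2\geq 15/16$ at every point. Therefore $\|w\|^2\leq\frac{16}{15}\cdot130t^2<144t^2$.
\end{proof}

\begin{theorem}\label{criterion}
Let $(A,L)$ be any polarized abelian variety of dimension $g$. Suppose $\eta(t)\leq1/4$, and put $t'=e^{1/g}t$. Then
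$$\mu(A,L)\leq t\,\Big(1+12g\big(\eta(t)+\eta(t')\big)\Big).$$
\end{theorem}

\begin{proof}
Let $D\equiv L$ be an effective $\QQ$-divisor with $\mult_0D=\nu$, and let $m,\theta,w$ be as above. For almost every $\xi\in\CC^g$, the function $\theta(\zeta\xi)/\zeta^{m\nu}$ is entire in $\zeta$ and not identically zero. The mean of the logarithm of its modulus over a circle centered at $0$ is a nondecreasing function of the radius. Compare the circles $|\zeta|^2=1$ and $|\zeta|^2=t'/t$, and average over $\xi\in B_t$. Since $\log|\theta|$ is locally integrable and $B_t$ is invariant under rotations, we get
$$\frac1{\vol B_{t'}}\int_{B_{t'}}\log|\theta|^2-\frac1{\vol B_t}\int_{B_t}\log|\theta|^2\geq m\nu\log\frac{t'}{t}=\frac{m\nu}{g}.$$

The mean of $\pi|z|^2$ over $B_t$ is $gt/(g+1)$. Substituting \eqref{potential}, we obtain
$$\frac{\nu}{g}\leq\frac{g}{g+1}(t'-t)+\int_Aw\,(\rho_t-\rho_{t'}).$$
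Since $e^{1/g}-1\leq(g+1)/g^2$, the first term on the right is at most $t/g$. By the Cauchy--Schwarz inequality and Lemma~\ref{norm}, the second is at most $12t(\eta(t)+\eta(t'))$. Multiply by $g$ and take the supremum over $D$.
\end{proof}

\section{Symplectic lattices}

Fix a polarization type $(d_1,\ldots,d_g)$, so that $\chi=d_1\cdots d_g$ and $L^g=g!\,\chi$. The imaginary part of the standard Hermitian form is a symplectic form on $\CC^g=\RR^{2g}$. Let $X$ be the set of lattices on which this form is integral of the given type. Each $\Lambda\in X$ has covolume $\chi$ and defines a polarized abelian variety $\CC^g/\Lambda$ of that type.

Choose $\Lambda_0\in X$. Then $X=G/\Gamma$, where $G=\Sp(2g,\RR)$ and $\Gamma$ is the stabilizer of $\Lambda_0$. The group $\Gamma$ is arithmetic, so $X$ carries a $G$-invariant probability measure $d\Lambda$. The next statement is the symplectic case of the mean value theorem of Siegel and Weil \cite{S, W}. We recall the argument in order to cover all polarization types.

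\begin{lemma}\label{siegel}
For a bounded measurable function $f\geq0$ on $\RR^{2g}$ with compact support, we have
$$\int_X\sum_{v\in\Lambda\setminus\{0\}}f(v)\,d\Lambda=\frac1\chi\int_{\RR^{2g}}f.$$
\end{lemma}

\begin{proof}
We use two facts from reduction theory, cf.\ \cite{Bo}. An arithmetic group has finitely many orbits on the rational parabolic subgroups. An arithmetic subgroup of a connected group without nontrivial rational characters has finite covolume.

By the first fact, $\Gamma$ has finitely many orbits on the primitive vectors $v\in\Lambda_0$. The group $G$ acts transitively on $\RR^{2g}\setminus\{0\}$ and preserves Lebesgue measure. The stabilizer $G_v$ is the semidirect product of $\Sp(2g-2,\RR)$ and a Heisenberg group, so $\Gamma\cap G_v$ has finite covolume in $G_v$ by the second fact. By unfolding, the orbit $\Gamma v$ contributes $c_v\int f$ to the left side, where $c_v<\infty$ does not depend on $f$. The orbit of $nv$ contributes $n^{-2g}c_v\int f$. Hence the left side equals $c\int f$ for a finite constant $c$.

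To find $c$, let $f$ be the characteristic function of the ball of radius $R\geq1$, divided by its volume. For each $\Lambda$, the sum tends to $1/\chi$ as $R\to\infty$. The ball is covered by $O(R^{2g})$ balls of radius $1$, each of which contains at most $\#\{v\in\Lambda\mid |v|\leq2\}$ lattice points. This number is integrable on $X$, as we have just seen. Dominated convergence gives $c=1/\chi$.
\end{proof}

Write $\eta_\Lambda(t)$ for the discrepancy of $\CC^g/\Lambda$.

\begin{lemma}\label{variance}
For every $t>0$, we have
$$\int_X\eta_\Lambda(t)^2\,d\Lambda=\frac{L^g}{t^g}.$$
\end{lemma}

\begin{proof}
Put $f(v)=\vol(B_t\cap(B_t+v))$, so that $f(0)=\vol B_t$ and $\int f=(\vol B_t)^2$. Since $\rho_t$ has mean $1$, unfolding the integral of $\rho_t^2$ gives
$$1+\eta_\Lambda(t)^2=\|\rho_t\|^2=\frac{\chi}{(\vol B_t)^2}\sum_{v\in\Lambda}f(v).$$
The term $v=0$ contributes $\chi/\vol B_t=L^g/t^g$. By Lemma~\ref{siegel}, the total contribution of the other terms has mean $1$ over $X$.
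\end{proof}

\begin{theorem}\label{lattice}
For every polarization type, there is a polarized abelian variety $(A,L)$ of that type with
$$\mu(A,L)<\Big(1+\frac2g\Big)\big(100\,g^4L^g\big)^{1/g}.$$
\end{theorem}

\begin{proof}
Let $t=(100g^4L^g)^{1/g}$ and $t'=e^{1/g}t$. By Lemma~\ref{variance} and the Cauchy--Schwarz inequality,
$$\int_X\big(\eta_\Lambda(t)+\eta_\Lambda(t')\big)\,d\Lambda\leq\frac{1+e^{-1/2}}{10g^2}<\frac1{6g^2}.$$
So some $\Lambda\in X$ satisfies $\eta_\Lambda(t)+\eta_\Lambda(t')<1/(6g^2)$. In particular $\eta_\Lambda(t)<1/4$, and Theorem~\ref{criterion} gives $\mu<t(1+2/g)$ for $\CC^g/\Lambda$.
\end{proof}

\section{General abelian varieties}

The definition of $\mu$ involves all multiples of $L$, so the usual semicontinuity argument extends Theorem~\ref{lattice} only to a very general abelian variety. To obtain a Zariski open set, we approximate $\mu$ by a single multiple. Let $M_k(A,L)$ be the largest multiplicity at $0$ of an effective integral divisor numerically equivalent to $kL$. The proof of the next lemma follows the method of \cite{EL}.

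\begin{lemma}\label{approx}
For every $k\geq2$, we have
$$\frac{M_k(A,L)}{k}\leq\mu(A,L)\leq\frac{M_k(A,L)+g}{k-1}.$$
\end{lemma}

\begin{proof}
The first inequality holds by definition. Let $D\equiv L$ be an effective $\QQ$-divisor with $\mult_0D=\nu$, and let $\JJ$ be the multiplier ideal of $(k-1)D$. The canonical bundle of $A$ is trivial and $kL-(k-1)D$ is ample. By Nadel's vanishing theorem \cite[Theorem 9.4.8]{L2},
$$H^i(A,L^{\otimes k}\otimes P\otimes\JJ)=0\quad\text{for all } i>0 \text{ and } P\in\Pic^0(A).$$
Hence $h^0(A,L^{\otimes k}\otimes P\otimes\JJ)$ is independent of $P$. If it were zero, the nonzero sheaf $L^{\otimes k}\otimes\JJ$ would have zero Fourier--Mukai transform. This is impossible, since the transform is an equivalence of derived categories \cite{M}. So $L^{\otimes k}\otimes\JJ$ has a nonzero section.

The exceptional divisor of the blow-up of $0$ has discrepancy $g-1$. Therefore every germ in $\JJ$ vanishes at $0$ to order at least $\lfloor(k-1)\nu\rfloor-g+1$. It follows that $M_k(A,L)\geq(k-1)\nu-g$.
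\end{proof}

\begin{theorem}\label{main}
Fix $g\geq2$ and a polarization type. For all $(A,L)$ in a dense Zariski open subset of the corresponding moduli space, we have
$$L^g\leq\mu(A,L)^g<740\,g^4\,L^g.$$
In particular, $\mu(A,L)=(1+O(\log g/g))\,(L^g)^{1/g}$, with an absolute implied constant.
\end{theorem}

\begin{proof}
The lower bound is \eqref{count}. Put $c=(740g^4L^g)^{1/g}$. Since $100(1+2/g)^g<100e^2<740$, Theorem~\ref{lattice} provides $(A_0,L_0)$ with $\mu_0=\mu(A_0,L_0)<c$. Choose $k\geq 2$ so large that $(k\mu_0+g)/(k-1)<c$. Let $U$ be the locus in the moduli space where $M_k\leq k\mu_0$. By Lemma~\ref{approx}, it contains $(A_0,L_0)$, and $\mu<c$ on $U$.

The moduli space is irreducible, so it remains to check that $U$ is open. Pass to a finite cover carrying a universal family. The effective divisors in the class $kL$ on its fibers are parameterized by a scheme that is proper over the base, namely a bundle of projective spaces over a torsor under the dual abelian scheme. Having multiplicity greater than $k\mu_0$ at the origin is a closed condition on this scheme. The complement of $U$ is the image of that closed subset, hence it is closed.
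\end{proof}

\begin{corollary}\label{theta}
Let $(A,\Theta)$ be a general principally polarized abelian variety of dimension $g\geq 2$. For all $m\geq1$, $D\in|m\Theta|$ and $x\in A$, we have
$$\mult_xD<m\,(740\,g^4\,g!)^{1/g}.$$
Moreover, $\mu(A,\Theta)=g/e+O(\log g)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main} with $\Theta^g=g!$. By Stirling's formula, both $(g!)^{1/g}$ and $(740g^4g!)^{1/g}$ equal $g/e+O(\log g)$.
\end{proof}

\begin{example}
For a general $(A,\Theta)$, we get $37.9<\mu<48.9$ when $g=100$, and $369<\mu<383$ when $g=1000$.

Some generality assumption is needed. A product of elliptic curves has $\mu=g$. By the Riemann singularity theorem, the theta divisor of a hyperelliptic Jacobian has a point of multiplicity $\lfloor(g+1)/2\rfloor$. A very general such Jacobian is simple, so for large $g$ one cannot replace ``general'' by ``simple'' in Corollary~\ref{theta}.
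\end{example}

\begin{remark}
The open set in Corollary~\ref{theta} contains points defined over number fields. Since $\Sp(2g,\QQ)$ is dense in $\Sp(2g,\RR)$, it also meets every isogeny class.
\end{remark}

The constant in Theorem~\ref{main} is independent of the polarization type. This allows us to pass from one point to any number of points by isogenies.

\begin{corollary}\label{points}
Let $(A,L)$ be a very general polarized abelian variety of a given type, and let $r\geq1$. Let $S\subset A$ be either a subgroup of order $r$ or a set of $r$ very general points. Then every effective $\QQ$-divisor $D\equiv L$ satisfies
$$\frac1r\sum_{x\in S}\mult_xD<(740\,g^4)^{1/g}\Big(\frac{L^g}{r}\Big)^{1/g}.$$
\end{corollary}

\begin{proof}
Suppose first that $S$ is a subgroup. Let $p:A\to A'=A/S$ be the quotient, and let $L'$ be the divisor class $p_*L$. Then $p^*L'\equiv rL$, so $L'$ is ample and $(L')^g=r^{g-1}L^g$.

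The triples $(A,L,S)$ form countably many irreducible families. Each of them is finite over the moduli space of $(A,L)$ and dominates the moduli space of $(A',L')$, because these spaces are quotients of the same Siegel space by commensurable groups. Hence, for a very general $(A,L)$, Theorem~\ref{main} applies to all the quotients $(A',L')$. Since $p$ is \'etale and $p_*D\equiv L'$, we get
$$\sum_{x\in S}\mult_xD=\mult_0\,p_*D<(740\,g^4\,r^{g-1}L^g)^{1/g}.$$
Dividing by $r$ gives the claim for subgroups.

Now fix integers $m\geq 1$ and $k_1,\ldots,k_r\geq 0$. Consider the tuples $(x_1,\ldots,x_r)\in A^r$ for which some effective integral divisor in the class $mL$ has multiplicity at least $k_i$ at each $x_i$. They form a closed subset of $A^r$. If the numbers $k_i/m$ violate the asserted inequality, this subset misses every tuple that lists a subgroup of order $r$, so it is proper. A very general tuple avoids these countably many proper subsets.
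\end{proof}

By the parameter count used for \eqref{count}, Corollary~\ref{points} is sharp up to the factor $(740g^4)^{1/g}$, which tends to $1$ and does not depend on $r$. When $r$ exceeds a threshold depending on $(A,L)$ and $g\geq3$, the maximality of multipoint Seshadri constants proved in the preprint \cite{O} gives the exact bound $(L^g/r)^{1/g}$ for very general points. That result does not cover a single point.

Theorem~\ref{main} determines the leading term of $\mu$, but not its exact value. Equality in \eqref{count} fails for a general principally polarized surface, where the image of $\Theta$ under multiplication by $2$ has class $4\Theta$ and a point of multiplicity $6$, cf.\ \cite{St}. We do not know whether equality holds for a very general $(A,L)$ when $g$ is large.

\end{document}
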